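\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbb X}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fw}{\mathfrak w}
\newcommand{\fz}{\mathfrak z}
\newcommand{\bS}{\mathbf S}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Fifth moment and joint value distribution]{The fifth moment and the joint value distribution of Hecke--Maass cusp forms}
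\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the smooth fifth moment tends to zero along a density one set of Hecke--Maass cusp forms, and that along this set all absolute moments of order less than six are Gaussian. With no exceptional set, we prove that any fixed number of distinct Hecke--Maass cusp forms converge in distribution to independent Gaussians. This is the distributional form of the joint random wave conjecture of Hua, Huang and Li. The proofs rest on a rigidity theorem for stationary solutions of the Helmholtz equation and on a lossless bound for $L^p$-norms on average.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Value distribution of Hecke--Maass cusp forms}

Berry's random wave model \cite{Berry} predicts that eigenfunctions of a chaotic system have Gaussian values at high energy. For the modular surface $\X=\mathrm{SL}(2,\mathbb Z)\backslash\mathbb H$ the prediction was formulated and tested by Hejhal and Rackner \cite{HR}. Let $\dd\nu=\frac3\pi\frac{\dd x\dd y}{y^2}$. Let $\{\phi_j\}$ be the real Hecke--Maass cusp forms, orthonormal for $\nu$, with eigenvalues $1/4+t_j^2$ in increasing order. Write $N,N_1,N_2,\dots$ for independent standard Gaussians. Hua, Huang and Li \cite{HHL} conjectured that for $\psi\in C_c^\infty(\X)$ and distinct $j_1,\dots,j_k\to\infty$,
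\begin{equation}\label{HHL}
 \int_\X\psi\,\phi_{j_1}^{a_1}\cdots\phi_{j_k}^{a_k}\,\dd\nu\longrightarrow \E[N_1^{a_1}\cdots N_k^{a_k}]\int_\X\psi\,\dd\nu .
\end{equation}

For one form this is known up to the fourth moment. The second moment is quantum unique ergodicity (QUE), proved by Lindenstrauss \cite{Lin} and Soundararajan \cite{Sou}. Huang \cite{Huang} proved that the smooth cubic moment tends to zero, and Wang and Zhang \cite{WZ} study cubic moments on other surfaces. The fourth moment was obtained by Zhu \cite{Zhu}, after a conditional asymptotic of Buttcane and Khan \cite{BK} and an upper bound of Ki \cite{Ki}. For two forms, the unweighted case $a_1=a_2=2$ is proved in \cite{HHL} under the generalized Riemann and Ramanujan conjectures. Our first result reaches the fifth moment.

\begin{theorem}\label{thm:fifth}
There is a set $\mathcal J\subset\mathbb N$ of density one such that, for every $\psi\in C_c(\X)$ and $0<p<6$,
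\[
 \int_\X\psi\,\phi_j^5\,\dd\nu\to0,\qquad \int_\X\psi\,|\phi_j|^p\,\dd\nu\to\E|N|^p\int_\X\psi\,\dd\nu
\]
as $j\to\infty$ in $\mathcal J$. Moreover \eqref{HHL} holds for indices in $\mathcal J$ whenever $a_1+\dots+a_k\le5$.
\end{theorem}

We do not compute these moments. We determine the limiting distribution directly, and for this no form has to be excluded.

\begin{theorem}\label{thm:joint}
Fix $k\ge1$, a bounded measurable function $\psi$ on $\X$, and a continuous function $F$ on $\R^k$ with $F(x)\ll1+|x|^4$. Then, as the distinct indices $j_1,\dots,j_k$ tend to infinity,
\[
 \int_\X\psi\,F(\phi_{j_1},\dots,\phi_{j_k})\,\dd\nu\longrightarrow\E F(N_1,\dots,N_k)\int_\X\psi\,\dd\nu .
\]
\end{theorem}

The relative sizes of the eigenvalues are arbitrary. For example, each of the $2^k$ sign patterns of $(\phi_{j_1},\dots,\phi_{j_k})$ occupies a proportion $2^{-k}+o(1)$ of any fixed set of positive area.

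\begin{remark}
We do not obtain the fifth moment for every form, and our proofs give no rate of convergence. One peak of height $t_j^{2/5}$ and width $1/t_j$ would change the fifth moment by a constant. The bound $t_j^{5/12+\varepsilon}$ of Iwaniec and Sarnak \cite{IS} does not exclude such a peak.
\end{remark}

\subsection{Stationary waves and $L^p$-norms}

Seen at the scale of a wavelength around a random point, eigenfunctions converge along subsequences to stationary random solutions of the Helmholtz equation \cite{ABL,Ing}. Our first technical result identifies such fields.

\begin{theorem}\label{thm:rigid}
Let $X$ be a real stationary ergodic random field on $\R^2$ with finite fourth moment. Suppose that its spectral measure is absolutely continuous with respect to arc length on the unit circle. Then $X$ is Gaussian.
\end{theorem}

The second supplies uniform integrability. It is essential that no factor $T^\varepsilon$ is lost.

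\begin{theorem}\label{thm:Lp}
Let $K\subset\X$ be compact, $2\le p<6$ and $\eta>0$. There is $M$ such that, for all $T\ge1$, at most $\eta T^2$ forms with $T\le t_j\le2T$ satisfy $\|\phi_j\|_{L^p(K)}>M$.
\end{theorem}

Foia\c s and Str\u atil\u a \cite{FS} discovered that a spectral measure can force an ergodic process to be Gaussian. Their measures live on Kronecker sets, which have no additive relations. Bourgain's derandomization on the torus \cite{Bou} also needs few relations. The circle has many relations of every length above four. Curvature alone does not suffice either, since theta sums have non-Gaussian limits \cite{Mar} with spectrum on a parabola.

We prove Theorem \ref{thm:rigid} by contradiction. A wave which maximizes a measure of non-Gaussianity satisfies a nonlinear equation whose linearization is compact. This makes its group of symmetries a Lie group. We then follow two nearby orbits, in the spirit of Ratner \cite{Rat}. They can separate only by a slow drift along the symmetries, and the drift obeys a transport equation. An algebraic argument, which fails for the parabola, shows that the drift is affine on a suitable commutative subgroup. As a result two independent samples agree on large discs, up to a rotation, far too often.

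To pass to Theorem \ref{thm:joint} we use QUE and Zhu's theorem to check the hypotheses of Theorem \ref{thm:rigid}. We then use an entropy bound to show that every ergodic coupling of the limits is Gaussian. Entropy was used to prove Gaussianity on random regular graphs in \cite{BS}. The proof of Theorem \ref{thm:Lp} uses the link between small scale equidistribution and $L^p$-norms found in \cite{HezR,Sog}, together with Ki's integration in the vertical variable \cite{Ki}.

\subsection{Plan for this paper}
In \S\ref{sec:prelim} we collect the arithmetic inputs and the basic facts on stationary waves. We prove Theorem \ref{thm:rigid} in \S\ref{sec:rigid} and Theorem \ref{thm:Lp} in \S\ref{sec:Lp}. Theorems \ref{thm:fifth} and \ref{thm:joint} are deduced in \S\ref{sec:value}.

\medskip
\textbf{Notation.} We write $e(x)=e^{2\pi ix}$, $B_R$ for the ball of radius $R$ about the origin, and $\avg$ for a normalized integral. The measure $\sigma$ is normalized arc length on the unit circle, and $\nabla^2$ is the Euclidean Laplacian.

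\section{Preliminaries}\label{sec:prelim}

\subsection{Hecke--Maass cusp forms}
We use two theorems. The first is QUE in phase space \cite{Lin,Sou}: the microlocal lifts of the $\phi_j$ converge to the Liouville probability measure on $S^*\X$. The second is \cite[Theorem 1.1]{Zhu}:
\begin{equation}\label{Zhu}
 \int_\X\phi_j^4\,\dd\nu\to3 .
\end{equation}

Let $\phi=\phi_j$ have spectral parameter $t$ and Hecke eigenvalues $\lambda_j(n)$. Put $L_j=L(1,\mathrm{Sym}^2\phi_j)$ and $\tilde\lambda(n)=L_j^{-1/2}\lambda_j(n)$. Write $\phi(x+iy)=\sum_{n\ne0}\hat\phi_y(n)e(nx)$. If $y$ lies in a compact subset of $(0,\infty)$ and $\rho=2\pi ny/t$ in a compact subset of $(0,1)$, then
\begin{equation}\label{Debye}
 \hat\phi_y(n)=c_\phi\sqrt{y/t}\,\tilde\lambda(n)\Big((1-\rho^2)^{-1/4}\sin\big(t\Psi(\rho)+\tfrac\pi4\big)+O(1/t)\Big),
\end{equation}
where $|c_\phi|\asymp1$ and $\rho\Psi'(\rho)=-\sqrt{1-\rho^2}$. We also have
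\begin{equation}\label{RS}
 \sum_{n\le Ct}\tilde\lambda(n)^2\ll_Ct .
\end{equation}
These facts are standard; see \cite[\S2]{Zhu}.

\subsection{Kuznetsov trace formula}
\begin{lemma}\label{lem:Kuz}
Let $(a_m)$ be supported on $n_0$ positive integers $m\ll T^2$, with $|a_m|\le1$. Then
\[
 \sum_{T\le t_j\le2T}L_j^{-1}\Big|\sum_ma_m\lambda_j(m)\Big|^2\ll T^2n_0+T^{1+\varepsilon}n_0^2 .
\]
\end{lemma}

\begin{proof}
Majorize the indicator of $[T,2T]$ by $O(T^\varepsilon)$ Gaussians of width $T^{1-\varepsilon}$, add the nonnegative continuous spectrum, and apply the Kuznetsov formula. The diagonal is $O(T^2n_0)$. Both parities are included, so only the $J$-Bessel transform occurs. By \cite[Lemma 7.1]{You} it is $O(T^{1+\varepsilon})$, and arguments below $T^{2-3\varepsilon}$ contribute negligibly. Thus only moduli $c\ll T^{3\varepsilon}$ matter, and we estimate these trivially.
\end{proof}

\subsection{Stationary waves}
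A \emph{system} is an ergodic action of $\R^2$ on a standard probability space $(\Omega,\mu)$. We write $Y(x)$ for the translate of a function $Y$ by $x$, and $\sigma_Y$ for its spectral measure. If $\sigma_Y$ is supported on the unit circle, then $Y(x)$ is smooth and $\nabla^2Y+Y=0$. A \emph{wave} is a real $Y\in L^4$ with $\sigma_Y=s\,\sigma$. We call $s$ its density.

The next lemma reflects the fact, used by Zygmund \cite{Zyg}, that four unit vectors with sum zero cancel in pairs.

\begin{lemma}\label{lem:Wick}
If $Y\in L^4$ is real and $\sigma_Y$ is supported on the unit circle, then
\[
 \E Y^4=3(\E Y^2)^2-3\sum_\xi\sigma_Y(\{\xi\})^2 .
\]
\end{lemma}

\begin{proof}
The function $M=\E\,Y(x_1)\cdots Y(x_4)$ is bounded, as are all its derivatives. Let $D_l$ and $\bar D_l$ be the operators $-i(\partial_1\pm i\partial_2)$ in the variable $x_l$. On $M$ we have $D_l\bar D_l=1$ and $\sum D_l=\sum\bar D_l=0$. Hence
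\[
 (D_1+D_2)(D_1+D_3)(D_1+D_4)M=\Big(D_1^2\sum D_l+D_1D_2D_3D_4\sum\bar D_l\Big)M=0 .
\]
So $m(a,b,c)=M(a+b+c,a,b,c)$ satisfies $\partial_{\bar a}\partial_{\bar b}\partial_{\bar c}m=0$. Three applications of Liouville's theorem give
\[
 \sum_{\epsilon\in\{0,1\}^3}(-1)^{\epsilon_1+\epsilon_2+\epsilon_3}m(\epsilon_1a,\epsilon_2b,\epsilon_3c)=0 .
\]
Take means over $a$, then $b$, then $c$, using ergodicity and Wiener's theorem. A term with one nonzero $\epsilon_l$ gives $(\E Y^2)^2$. A term with two gives $\sum\sigma_Y(\{\xi\})^2$. The last term gives the mean of $\sum\sigma_Y(\{\xi\})^2e^{2ic\cdot\xi}$, which is zero.
\end{proof}

Thus $\|Y\|_4^4=3\|Y\|_2^4$ for waves, and the waves of a system form a closed subspace $\cH$ of real $L^2$. Let $\Pi$ be the projection onto $\cH$. Conditional expectation onto a factor preserves waves, so $\Pi$ is compatible with extensions of the system.

By polarization, any four waves satisfy Wick's formula. If the $Y_i$ are orthonormal waves, then the functions $Y_iY_l$ $(i<l)$ and $(Y_i^2-1)/\sqrt2$ are therefore orthonormal. By Bessel's inequality, for bounded $G$ of mean zero the operator $K_GY=\Pi(GY)$ on $\cH$ satisfies
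\begin{equation}\label{HS}
 \|K_G\|_{\rm HS}^2\le2\|G\|_2^2 .
\end{equation}

\begin{lemma}\label{lem:limit}
Let $\mathbf Y_n$ be tuples of waves, on varying systems, whose covariance functions converge pointwise to a function $r$. Suppose that the spectral measure of $r$ is absolutely continuous with respect to $\sigma$. Then a subsequence of the fields $\mathbf Y_n(x)$ converges in law, and almost every ergodic component of the limit is a tuple of waves with covariance $r$.
\end{lemma}

\begin{proof}
The fields and their derivatives are bounded in $L^4$. This gives tightness, and the limit lies in $L^4$ and has covariance $r$. Consider the average over $x\in B_R$ of a product $Y(x)Y'(x+h)$ of two entries of the limit. By Fatou's lemma its variance is at most the value that Wick's formula assigns to $r$. This tends to zero as $R\to\infty$.
\end{proof}

\subsection{An averaging lemma}\label{subsec:avg}
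We need the following form of velocity averaging \cite{GLPS,Ger}.

\begin{lemma}\label{lem:avg}
Let $U\subset\R^d$ be open, let $\cT$ be an inner product space, and let $F_n:\cT\to L^2(U)$ be linear. Assume that $\limsup_n\sum_l\|F_n(T_l)\|_2^2\le C$ for every finite orthonormal family $(T_l)$. Call $(\beta_i,T_i)_{i\le d}$, with $\beta_i\in C^\infty(U)$ and $T_i\in\cT$, a \emph{law} if $\sum_i\partial_i(\beta_iF_n(T_i))$ is precompact in $H^{-1}_{\rm loc}$. Suppose that for each $s\in U$ and $k\in\R^d\setminus\{0\}$ the vectors $\sum_ik_i\beta_i(s)T_i$ coming from laws are dense in $\cT$. Then $F_n(T)$ is precompact in $L^2_{\rm loc}$ for every $T$.
\end{lemma}

\begin{proof}
Fix $T$, $\epsilon>0$ and a compact subset of $U$. Finitely many laws suffice to approximate $T$ within $\epsilon$ at every $(s,k)$ with $s$ in this set and $|k|=1$. Let $\cT_0$ be the span of $T$ and the vectors involved. Along a subsequence $F_n|_{\cT_0}$ converges weakly and has a microlocal defect measure $\mathcal M$ \cite{Ger,Tar}. It takes values in the nonnegative Hermitian forms on $\cT_0$ and has total trace at most $C$. By the localization principle, the vector $\sum k_i\beta_i(s)T_i$ of each law is null for $\mathcal M$. So $\mathcal M(T,T)\le\epsilon^2\operatorname{tr}\mathcal M$ over the compact set. On that set $F_n(T)$ is therefore asymptotically within $C^{1/2}\epsilon$ of its weak limit.
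\end{proof}

We shall apply this to \emph{local averages}. Suppose that a sequence of smooth fields, magnified by factors $R_n\to\infty$ around a point $s$, converges in law jointly with $s$ to $\dd s\,J_s$, where each $J_s$ is stationary. Let $Q$ run over countably many quadratic expressions in the magnified field and its derivatives. Let $\langle Q\rangle_n(s)$ be the mollification of $Q$ at scale $M_n/R_n$.

If $M_n\to\infty$ slowly enough, the mean ergodic theorem shows that $\langle Q\rangle_n$ converges in law, jointly with $s$ and the field, to the mean of $Q$ over the ergodic component. Second moments converge too, provided that the fourth powers of the fields and their derivatives are uniformly integrable. So if $\langle Q\rangle_n$ is precompact in $L^2_{\rm loc}$, then for almost every $s$ almost all components of $J_s$ give $Q$ the same mean, namely the weak limit of $\langle Q\rangle_n$. Note also that $R_n^{-1}\nabla\langle Q\rangle_n\to0$ in $L^2_{\rm loc}$ when the fields and their derivatives are bounded in $L^4_{\rm loc}$.

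\section{Rigidity of stationary waves}\label{sec:rigid}

In this section we prove Theorem \ref{thm:rigid}. Waves of bounded density are dense in $\cH$. So if the theorem fails, some such wave $S$ has $\E e^{iS}\ne e^{-\|S\|^2/2}$. For a suitable $\alpha$ and $f(u)=\cos(u+\alpha)$ we then have
\[
 \Delta(S):=\E f(S)-e^{-\|S\|^2/2}\cos\alpha>0 .
\]
We assume this and derive a contradiction.

\subsection{An extremal wave}

\begin{lemma}\label{lem:EL}
There are a nonzero wave $S$, a bounded even multiplier $\cL$, and a function $g$ with $g'$ and $g''$ bounded and $\E g'(S)=0$, such that $S=\cL\Pi g(S)$.
\end{lemma}

\begin{proof}
Fix $\eta>0$ so small that $\Delta(S)-\eta\int s^2\dd\sigma$ has a positive supremum over all waves on all systems, where $s$ is the density of $S$. Along a maximizing sequence we may assume that the densities converge weakly in $L^2(\sigma)$. By Lemma \ref{lem:limit}, some ergodic component of a limit attains the supremum. Call it $S$. Then $\Delta(S)>0$.

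Put $g(u)=f'(u)-u\,\E f''(S)$. Let $Y$ be a wave of bounded density, and let $s_{S,Y}$ be the cross-spectral density. Differentiating in the direction $Y$ and using $f''=-f$, we get
\[
 \E[g(S)Y]=\int(\Delta(S)+4\eta s)\operatorname{Re}s_{S,Y}\,\dd\sigma .
\]
Take $\cL=(\Delta(S)+4\eta s)^{-1}$ and replace $Y$ by $\cL Y$.
\end{proof}

Put $G=g'(S)$. In any ergodic extension let $\cE$ be the kernel of $1-\cL K_G$ on $\cH$. It can only grow under further extension, and by \eqref{HS} its dimension is bounded. Choose an extension where the dimension is maximal, and an orthonormal basis $E_1,\dots,E_m$ of $\cE$. From now on $(\Omega,\mu)$ is the system generated by $\bS_0=(S,E_1,\dots,E_m)$.

In every ergodic extension of $\Omega$ the kernel is exactly $\cE$, and $\dist(Y,\cE)\ll\|(1-\cL K_G)Y\|$ by compactness. The constant is uniform in the extension. Indeed, countably many ergodic extensions are factors of a single one, namely an ergodic component of their relative product.

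In a self-joining of $\Omega$ we mark the second copy by a prime. In an ergodic self-joining, Lemma \ref{lem:EL} and Taylor's formula give $(1-\cL K_G)(S'-S)=O(\|S'-S\|_4^2)$ in $L^2$. By Lemma \ref{lem:Wick},
\begin{equation}\label{tangent}
 \dist(S'-S,\cE)\ll\|S'-S\|^2 .
\end{equation}

\subsection{The centralizer}
Let $\cZ$ be the group of automorphisms of $(\Omega,\mu)$ commuting with $\R^2$. We view them as unitary operators, with the strong topology.

\begin{lemma}\label{lem:Lie}
$\cZ$ is a Lie group. There is $c>0$ such that every ergodic self-joining with $\|\bS_0'-\bS_0\|\le c$ is the graph of some $z\in\cZ$, and $z\to1$ as $\|\bS_0'-\bS_0\|\to0$.
\end{lemma}

\begin{proof}
Let $P_\cE$ be the projection onto $\cE$. Consider an ergodic joining of three copies in which $\bS_0'$ and $\bS_0''$ are within $c$ of $\bS_0$ and $P_\cE\bS_0'=P_\cE\bS_0''$. We claim that $\bS_0'=\bS_0''$.

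The space $\cE'$ is within $O(c)$ of $\cE$. So \eqref{tangent}, applied to the last two copies, gives $\dist(S''-S',\cE)\le\frac12\|S''-S'\|$. As $S''-S'\perp\cE$, we get $S''=S'$ and hence $\cE''=\cE'$. Since $P_\cE$ is injective on $\cE'$, the bases agree as well. This proves the claim.

Now take an ergodic self-joining with $\|\bS_0'-\bS_0\|\le c$. Apply the claim to the ergodic components of its relative square over the first copy. It follows that the second copy is a function of the first. By symmetry the joining is a graph.

Let $z_n\in\cZ$ satisfy $\|z_n\bS_0-\bS_0\|\le c$. By Lemma \ref{lem:limit}, a subsequence of their graphs converges to a joining whose ergodic components share one covariance. By the claim these components are all the same graph. So $W=\{z:\|z\bS_0-\bS_0\|\le c\}$ is a compact neighbourhood of $1$. Only $z=1$ fixes $\bS_0$, which gives the last assertion.

Suppose that all powers of $z$ lie in $W$, and let $Y=zS-S$. By \eqref{tangent}, $\|z^nY-Y\|\le\frac12\|Y\|$ for all $n$. So $\|z^nS-S\|\ge n\|Y\|/2$, which forces $Y=0$. Then $z$ acts on $\cE$ by an orthogonal matrix whose powers all stay near $1$. Hence $z=1$. A locally compact group without small subgroups is a Lie group \cite{MZ}.
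\end{proof}

\subsection{Choosing a commutative subalgebra}
The Lie algebra $\fz$ of $\cZ$ acts faithfully by skew-symmetric operators on the smooth vectors of $\cH$. Identities below are identities of such operators. The generators $e_1,e_2$ of $\R^2$ are central and satisfy $e_1^2+e_2^2=-1$. Since waves have no spectral atoms,
\begin{equation}\label{inj}
 c_1e_1+c_2e_2\ \text{ is injective for }(c_1,c_2)\in\mathbb C^2\setminus\{0\}.
\end{equation}

Let $\cV\subset\fz$ be abelian, with basis $v_1,\dots,v_d$. A \emph{relation} is a real polynomial $P$ with $P(v_1,\dots,v_d)=0$. We write $P_i$ for the operator $(\partial_iP)(v_1,\dots,v_d)$. A \emph{derivation} of $\cV$ is a linear map $\delta$ from $\cV$ to its centralizer in $\fz$ such that $\sum_iP_i\,\delta v_i=0$ for every relation $P$. A \emph{biderivation} is a bilinear map which is a derivation in each variable.

We call an abelian $\cV$ a \emph{tower} if it is spanned by pairs $(a_1,b_1)=(e_1,e_2)$, $(a_2,b_2),\dots,(a_n,b_n)$ such that
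\begin{equation}\label{tower}
 e_1a_l+e_2b_l\ \text{ is a polynomial in the }a_i,b_i\text{ with }i<l .
\end{equation}
For a derivation $\delta$ of a tower, $e_1\delta a_l+e_2\delta b_l$ is a polynomial in $\cV$ and the $\delta a_i,\delta b_i$ with $i<l$. It is zero if $\delta$ kills the pairs with $i<l$. Similarly, let $k$ be a nonzero linear form on $\cV$. The relation \eqref{tower} of the first pair on which $k$ does not vanish satisfies
\begin{equation}\label{elliptic}
 \sum_ik(v_i)P_i=c_1e_1+c_2e_2\quad\text{with }(c_1,c_2)\ne0 .
\end{equation}

Let $\Sigma$ be the complex zero set of the relations. By the spectral theorem it is the Zariski closure of the joint spectrum of $\cV$ on $\cH$. So each irreducible component carries a nonzero spectral subspace. By \eqref{inj}, no nonzero linear form in $e_1,e_2$ vanishes on a component.

The next lemma is where the circle differs from the parabola.

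\begin{lemma}\label{lem:unit}
Let $\delta:\cV\to\cV$ be a derivation of a tower, and let $u=e_1+ie_2$. Then $\delta u/u$ is constant on each irreducible component of $\Sigma$.
\end{lemma}

\begin{proof}
For $\tau\in\mathbb C$ the map $e^{\tau\delta}$ preserves $\Sigma$. The function $u$ has no zero on $\Sigma$, because $u(e_1-ie_2)=-1$. So for $\xi\in\Sigma$ the function $\tau\mapsto(e^{\tau\delta}u)(\xi)$ is entire, of exponential type and without zeros. It therefore equals $u(\xi)e^{\beta\tau}$, where $\beta$ is an eigenvalue of $\delta$. Thus the regular function $\delta u/u$ takes only finitely many values.
\end{proof}

\begin{lemma}\label{lem:tower}
There is a tower $\cV$ which has no nonzero biderivation and all of whose derivations take values in $\cV$.
\end{lemma}

\begin{proof}
We start with two facts.

(a) Let $\cU$ be a maximal tower in a subspace $\fw\subset\fz$. Let $\delta$ be a derivation of a tower $\cV\subset\cU$ whose values lie in $\fw$ and commute with $\cU$. Then $\delta\cV\subset\cU$. Indeed, by induction on $l$, the operator $e_1\delta a_l+e_2\delta b_l$ is a polynomial in $\cU$. Commuting it with $\delta a_l$ gives $e_2[\delta a_l,\delta b_l]=0$. So the pair $(\delta a_l,\delta b_l)$ extends the tower $\cU$, and hence lies in $\cU$.

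(b) Let $\cV\subset\cU$ be abelian. If $\delta:\cV\to\cU$ is a derivation, and $D$ is a derivation of $\cU$ which kills $\cV$, then $D\circ\delta$ is a derivation of $\cV$. To see this, apply $D$ to the relation $\sum P_i\,\delta v_i=0$.

Call a tower $\cU$ \emph{absorbing} if every tower inside $\cU$ which has a nonzero biderivation has one with values in $\cU$.

\emph{A maximal tower $\cU$ in $\fz$ is absorbing.} Suppose that $w\in\fz_{\mathbb C}$ is a joint eigenvector of $\operatorname{ad}\cU$ with eigenvalue $\chi\ne0$. Commuting $w$ with \eqref{tower}, for the first pair on which $\chi$ is nonzero, gives $(\chi(a_l)e_1+\chi(b_l)e_2)w=0$. This contradicts \eqref{inj}. So $\operatorname{ad}\cU$ consists of commuting nilpotent maps. They act on the biderivations of any tower in $\cU$. If there is a nonzero biderivation, there is therefore one whose values commute with $\cU$, and (a) applies.

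\emph{A minimal absorbing tower $\cU$ has no nonzero biderivation.} Otherwise it has one, $q$, with values in $\cU$. Take the first $l$ for which $D_1=q(a_l,\cdot)$ and $D_2=q(b_l,\cdot)$ are not both zero. Then
\begin{equation}\label{DD}
 e_1D_1w+e_2D_2w=0\qquad(w\in\cU).
\end{equation}
By Lemma \ref{lem:unit}, $D_iu=\beta_iu$ on any given component of $\Sigma$. By \eqref{DD}, $\beta_1e_1+\beta_2e_2$ vanishes there, so $\beta_1=\beta_2=0$. Thus $D_1$ and $D_2$ kill $e_1$ and $e_2$.

Now \eqref{DD} gives $e_2D_1D_2w=-e_1D_1^2w=e_2D_2D_1w$, so $D_1$ and $D_2$ commute. By \eqref{DD} and \eqref{inj} their joint eigenvalues vanish, so they are nilpotent. Let $\fw\subsetneq\cU$ be their common kernel, and let $\cU'$ be a maximal tower in $\fw$. By (b), the $D_i$ act on the $\cU$-valued biderivations of any tower in $\cU'$. If there is a nonzero one, there is one with values in $\fw$, and hence in $\cU'$ by (a). So $\cU'$ is absorbing, which contradicts minimality.

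Finally, let $\cV$ be maximal among the towers without nonzero biderivations, and let $\delta$ be a derivation of $\cV$. The map $(v,w)\mapsto[\delta v,\delta w]$ is a biderivation, so it vanishes and $\cV+\delta\cV$ is a tower. Let $q$ be a biderivation of this tower. By (b), the maps $q(v,w)$, $q(\delta v,w)$, $q(v,\delta w)$ and $q(\delta v,\delta w)$ are, in turn, biderivations of $\cV$. So they vanish and $q=0$. By maximality, $\delta\cV\subset\cV$.
\end{proof}

Fix such a $\cV$, with a Euclidean norm. Let $\fc$ be its centralizer in $\fz$, and let $\cG\subset\mathrm{GL}(\cV)$ be the group generated by the exponentials of its derivations. This group preserves the relations and each component of $\Sigma$.

Fix one component, and let $\mathcal N\subset\cV$ consist of the elements vanishing on it. By Lemma \ref{lem:unit}, each derivation satisfies $\delta e_1=\vartheta e_2$ and $\delta e_2=-\vartheta e_1$ on this component, for some constant $\vartheta$. It is real because the spectrum is purely imaginary. So every $A\in\cG$ acts on $\R^2$ as a rotation modulo $\mathcal N$. There are nonzero waves fixed by $\mathcal N$. After a spectral cutoff and a smoothing we obtain one, $T_0$, which has norm one, has bounded density, and is smooth for $\exp\fc$.

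\subsection{Pairs of orbits at large scales}
Choose a finite tuple of $\cZ$-smooth waves such that $\zeta\mapsto\zeta\bS$ is injective on $\fz$. Enlarge it so that the following holds for each $P$ in a finite generating set of the relations: if $\zeta_i\in\fc$ and $\sum P_i\zeta_i$ kills the tuple, then $\sum P_i\zeta_i=0$. This is possible because these operators form a finite-dimensional space. Add $T_0$ and sufficiently good smooth approximations to the entries of $\bS_0$. Call the resulting tuple $\bS$. For a self-joining $J$ put $d(J)=\|\bS'-\bS\|_J$.

\begin{lemma}\label{lem:Vjoin}
For every $\cV$-ergodic self-joining $J$ there is $\zeta\in\fc$ with
\[
 \|\bS'-\bS-\zeta\bS\|_J\ll d(J)^2 .
\]
\end{lemma}

\begin{proof}
For smooth waves $T,Y$, let $c(T,Y)$ be the conditional expectation of $TY'$ on the $\R^2$-invariant sets. We show by induction on $l$ that it is invariant under $a_l$ and $b_l$. Let $p=e_1a_l+e_2b_l$. The inductive hypothesis and \eqref{tower} give $c(pT,Y)=c(T,pY)$, that is,
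\[
 \partial_{a_l}c(e_1T,Y)+\partial_{b_l}c(e_2T,Y)=0 .
\]
So $c(\cdot,Y)\in L^2(J)\otimes\cH$ is killed by $\partial_{a_l}\otimes e_1+\partial_{b_l}\otimes e_2$. By the spectral theorem, \eqref{inj} and Fubini's theorem, it is killed by both $\partial_{a_l}$ and $\partial_{b_l}$. This completes the induction.

Thus almost all $\R^2$-ergodic components of $J$ have the same correlations of waves. If $d(J)$ is small, Lemma \ref{lem:Lie} shows that they are all the graph of one $e^\zeta$ with $|\zeta|\ll d(J)$. The invariance of $J$ gives $\zeta\in\fc$, and we apply Taylor's formula. If $d(J)\gg1$ we take $\zeta=0$.
\end{proof}

Let $\cT\subset\cH$ be a dense space of countable dimension which consists of waves smooth for $\exp\fc$, is stable under $\fc$, and contains the entries of $\bS$. We realize $\Omega$ as a space of smooth sample paths $v\mapsto T(v\omega)$, with $v\in\cV$ and $T\in\cT$, which satisfy all the relations. Then $\cV$ acts continuously.

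By the ergodic theorem and Egorov's theorem there is a set $K$ with $\mu(K)>0.99$ such that, uniformly for $\omega\in K$, the empirical measures on $B_R\subset\cV$ tend to $\mu$ and the averages of $T^4$ tend to $\E T^4$, for each $T$ in a basis of $\cT$. All fourth powers below are therefore uniformly integrable.

Let $\omega_n,\omega_n'\in K$, let $A_n,A_n'\to1$ in $\cG$, and let $R_n\to\infty$. Along a subsequence, the images of Lebesgue measure under
\[
 s\mapsto\big(s,\ (R_nA_ns)\omega_n,\ (R_nA_n's)\omega_n'\big)
\]
converge to a measure $\dd s\,J_s$. For almost every $s$ the measure $J_s$ is $\cV$-invariant. Its marginals are absolutely continuous with respect to $\mu$, and so equal $\mu$. We call $(J_s)$ a \emph{limit family}.

\begin{lemma}\label{lem:family}
A limit family has the following properties.
\begin{itemize}
\item[(i)] For almost every $s$, the projection of $\bS'-\bS$ to the waves of the first copy takes one value $F(s)$ in almost all ergodic components of $J_s$. For every relation $P$ and every $T\in\cT$ we have $\sum_i\partial_i\langle F,P_iT\rangle=0$.
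\item[(ii)] $\int_{B_L}d(J_s)^2\dd s\ll_L\int_{B_1}d(J_s)^2\dd s$ for every $L\ge1$.
\end{itemize}
\end{lemma}

\begin{proof}
If $P$ is a relation, then so is $P(-\,\cdot)$, by taking adjoints. Let $u$ and $w$ be functions on $\cV$ which satisfy all the relations, read as differential equations. Expanding $P(-\partial_u)$ about $\partial_w$ in powers of $\partial_u+\partial_w$ gives
\begin{equation}\label{cons}
 \sum_i\partial_i(u\,P_iw)=\sum_{i,l}\partial_i\partial_lQ_{il}(u,w),
\end{equation}
where the $Q_{il}$ are bilinear differential expressions.

Take for $u$ an entry of $\bS((A_n'v)\omega_n')-\bS((A_nv)\omega_n)$, and take $w=T((A_nv)\omega_n)$. Let $F_n(T)=\langle uw\rangle_n$ be the local average. By \eqref{cons}, $\sum_i\partial_iF_n(P_iT)\to0$ in $H^{-1}_{\rm loc}$. Bessel's inequality in the limit gives the bound required in Lemma \ref{lem:avg}. The density condition follows from \eqref{inj} and \eqref{elliptic}. This proves (i).

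For (ii), let $\varrho$ be the spectral measure of $\bS$ on the dual of $\cV$. Under $J_s$ the spectral measure of $\bS'-\bS$ is $h(s,\xi)\dd\varrho(\xi)$, with $0\le h\le4$. Apply \eqref{cons} with $w$ a translate of $u$ and pass to the limit. We find that, for $\varrho$-almost every $\xi$, the function $h(\cdot,\xi)$ is invariant under the subspace $N_\xi\subset\cV$ spanned by the real and imaginary parts of the vectors $\nabla P(i\xi)$.

There is $\kappa>0$ such that, in every $\cV$-invariant self-joining, a set of $\varrho$-measure at most $\kappa$ carries at most half the spectral mass of $\bS'-\bS$. It suffices to check this for ergodic $J$. If $d(J)\gg1$, it follows from $h\le4$. If $d(J)$ is small, it follows from Lemma \ref{lem:Vjoin}, because the spectral measures of the $\zeta\bS$ with $\zeta\in\fc$ and $|\zeta|=1$ are uniformly absolutely continuous with respect to $\varrho$.

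By \eqref{elliptic}, a given unit vector is orthogonal to $N_\xi$ only for a null set of $\xi$. By compactness of the sphere there is $\tau>0$ such that, for every $s\ne0$, the projection of $s$ to $N_\xi$ is longer than $\tau|s|$ outside a set of $\xi$ of measure at most $\kappa$. Choose $\gamma>0$ with $(1+\gamma)\sqrt{1-\tau^2}\le1-\gamma$. For $|s|\le1+\gamma$ and $\xi$ outside that set, the space $s+N_\xi$ meets $B_{1-\gamma}$. Integrating along these spaces gives (ii) for $L=1+\gamma$. The general case follows by rescaling and iteration.
\end{proof}

For a function $u$ on $\cV$ write $\|u\|_R^2=\avg_{v\in B_R}|u(v)|^2$.

\begin{lemma}\label{lem:step}
There is $C_0$ with the following property. For every $L\ge2$ and every sufficiently small $\epsilon>0$ there is $R_0$ such that the following holds. Let $R\ge R_0$ and $\omega,\omega'\in K$. Let $A,A'\in\cG$ be within $1/R_0$ of the identity, and suppose that
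\[
 \|\bS((A'v)\omega')-\bS((Av)\omega)\|_R\le\epsilon .
\]
Then there are $A''\in\cG$ and $\zeta\in\fc$ with $\|A''-A'\|<C_0\epsilon/R$, $|\zeta|<C_0\epsilon$ and
\[
 \|\bS((A''v)\omega')-(\bS+\zeta\bS)((Av)\omega)\|_{LR}<\epsilon/4 .
\]
\end{lemma}

\begin{proof}
Otherwise there are $\epsilon_k\to0$ and, for each $k$, a sequence of counterexamples with $R_0\to\infty$. These give limit families $(J_s^k)$ with maps $F_k$. Put $d_k(s)=d(J_s^k)$, so that $\|F_k\|\le d_k$. By Lemma \ref{lem:family}(ii), $F_k/\epsilon_k$ is bounded in $L^2(B_{2L})$. By Lemmas \ref{lem:family}(i) and \ref{lem:avg}, its pairing with any wave is precompact in $L^2(B_L)$.

In particular $\langle F_k,\bS\rangle/\epsilon_k=-d_k^2/(2\epsilon_k)$ is precompact in $L^2(B_L)$. It tends to zero in $L^1$, so $\int_{B_L}d_k^4=o(\epsilon_k^2)$. Let $\zeta_k(s)\bS$ be the projection of $F_k(s)$ to $\fc\bS$. Along a subsequence $\zeta_k/\epsilon_k\to\zeta$ in $L^2(B_L)$. Lemma \ref{lem:Vjoin} gives
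\begin{equation}\label{lin}
 \int_{B_L}\|\bS'-\bS-\epsilon_k\zeta(s)\bS\|^2_{J_s^k}\,\dd s=o(\epsilon_k^2).
\end{equation}

The equations of Lemma \ref{lem:family}(i) pass to the limit. By the choice of $\bS$ they say that $\sum_iP_i\,\partial_i\zeta=0$ for all relations $P$. After mollification, the differential of $\zeta$ at each point is thus a derivation, and its Hessian is a biderivation. By Lemma \ref{lem:tower}, $\zeta(s)=\zeta_0+\delta s$, where $\zeta_0\in\fc$ and $\delta:\cV\to\cV$ is a derivation. Since $\avg_{B_1}\|\zeta\bS\|^2\le1$, both $\zeta_0$ and $\delta$ are bounded independently of $L$. This determines $C_0$.

In the $k$th sequence of counterexamples take $A''=A'\exp(-\epsilon_k\delta/R)$ and the element $\epsilon_k\zeta_0$. The square of the norm in the conclusion tends to
\[
 \avg_{s\in B_L}\|\bS'(-\epsilon_k\delta s)-\bS-\epsilon_k\zeta_0\bS\|^2_{J_s^k}.
\]
This is $o(\epsilon_k^2)$, by the invariance of $J^k_s$, Taylor's formula and \eqref{lin}. For large $k$ we have a contradiction.
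\end{proof}

\subsection{Proof of Theorem \ref{thm:rigid}}
We choose $L$ large, then $\epsilon$ small, then $R_0$ large. Put $R_n=L^nR_0$.

\emph{Many orbits stay together.} Choose $K_0\subset K$ of positive measure on which the ergodic averages of $1_K$ converge uniformly. By separability we may also assume that the functions $\bS(v\omega)$, $\omega\in K_0$, are within $\epsilon$ of one another in $\|\cdot\|_{R_0}$. We construct sets $K_n\subset K_0$ and maps $A_n:K_n\to\cG$, with $A_0=1$, such that the functions $\bS((A_n(\omega)v)\omega)$, $\omega\in K_n$, are within $\epsilon$ of one another in $\|\cdot\|_{R_n}$.

Fix $\omega\in K_n$ and apply Lemma \ref{lem:step} to each $\omega'\in K_n$. This gives $A_{n+1}(\omega')$ and $\zeta(\omega')$, which we choose measurably from countable dense sets. Divide the ball $|\zeta|<C_0\epsilon$ into $C_1$ cells, on each of which $\zeta\bS$ varies by at most $\epsilon/2$ in the norm concerned. Here $C_1$ is independent of $L$ and $\epsilon$. Let $K_{n+1}$ be the preimage of the most likely cell. The maps $A_n$ stay within $1/R_0$ of the identity. If $L\ge C_1^4$, then
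\[
 \mu(K_n)\gg R_n^{-1/4},
\]
with a constant independent of $n$.

\emph{Passing to the plane.} Let $n$ be large and $R=R_n/4$. Let $A\in\cG$ be within $3/R_0$ of the identity. Say that $(\omega,\omega')$ is \emph{$A$-matched} if $\omega\in K$ and the mean of $|\bS((Av)\omega)-\bS(v\omega')|^2$ is at most $C_2\epsilon^2$ over each ball $B_r\subset\cV$ with $r\le R$, and also over the disc of radius $R$ in $\R^2$. Here $C_2$ is a large constant, independent of $\epsilon$ and $R_0$.

Let $\omega,\omega'\in K_n$, $A=A_n(\omega)A_n(\omega')^{-1}$ and $|b|\le\epsilon$. Then $\|\bS((Av+b)\omega)-\bS(v\omega')\|_{2R}\ll\epsilon$. By the maximal inequality, Fubini's theorem and the choice of $K_0$, the pair $((Av+b)\omega,v\omega')$ is $A$-matched for at least half of the $v\in B_R$.

If a pair is both $A$-matched and $A'$-matched, then $\|A-A'\|\le1/R$. Otherwise take $r=1/\|A-A'\|$, so that $R_0/6\le r\le R$. Since $\omega\in K$ and $R_0$ is large, $\|\bS((Av)\omega)-\bS((A'v)\omega)\|_r^2$ is close to $\avg_{s\in B_1}\|\bS(r(A-A')s)-\bS\|^2$. This is bounded below, whereas the matching bounds it by $4C_2\epsilon^2$.

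Now consider the quadruples $(\omega,\omega',v,w)$ such that $\omega,\omega'\in K_n$, $|v|\le R$, $|w-Av|\le\epsilon$, and $(w\omega,v\omega')$ is $A$-matched, with $A$ as above. They have measure $\gg R^{d-1/2}$. Replace $(\omega,\omega')$ by $(w\omega,v\omega')$, which preserves $\mu\times\mu$. For a given matched pair, $A$ is determined up to $1/R$, so the possible $(v,w)$ have measure $O(R^d)$. Hence the matched pairs have probability $\gg R^{-1/2}$. By the choice of $T_0$, every matched pair satisfies
\begin{equation}\label{match}
 \avg_{x\in\R^2,\ |x|\le R}|T_0((\rho x)\omega)-T_0(x\omega')|^2\le\tfrac14\quad\text{for some }\rho\in\mathrm{SO}(2).
\end{equation}

\emph{The contradiction.} The covariance $r$ of $T_0$ satisfies $\int_{|x|\le R}r(x)^2\dd x\ll R$, because $T_0$ has bounded density. The same holds for the derivatives of $r$. By Wick's formula and Chebyshev's inequality, outside an event of probability $O(1/R)$ the means of $T_0^2$ and $|\nabla T_0|^2$ over the disc are within $1/4$ of $1$ for both samples. Put
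\[
 Q(\rho)=\avg_{|x|\le R}T_0((\rho x)\omega)\,T_0(x\omega').
\]
Outside that event $Q$ has derivative $O(R)$, and \eqref{match} gives $Q(\rho)\ge5/8$. So \eqref{match} implies $\int Q^4\dd\rho\gg1/R$. On the other hand, independence, the Cauchy--Schwarz inequality and Wick's formula give
\[
 \E Q(\rho)^4\le\avg_{x_1,\dots,x_4}\big(\E\,T_0(x_1)\cdots T_0(x_4)\big)^2\ll R^{-2}.
\]
Thus \eqref{match} has probability $O(1/R)$. This contradicts the lower bound $\gg R^{-1/2}$, and Theorem \ref{thm:rigid} follows. \qed

\section{$L^p$-norms on average}\label{sec:Lp}

In this section we prove Theorem \ref{thm:Lp}. Let $\phi=\phi_j$ and $T\le t=t_j\le2T$.

\subsection{Localizing the frequency}
The cusps are dense in the boundary of $\mathbb H$. So every unit covector can be moved by $\mathrm{SL}(2,\mathbb Z)$ to one which is neither horizontal nor vertical. Up to complex conjugation, $\phi$ agrees microlocally near such a covector with
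\[
 u(x+iy)=\sum_{n\ge1}w(n/t)\hat\phi_y(n)e(nx).
\]
Here $y$ ranges over a short interval $Y$, and $w$ is a smooth function supported on an interval on which $2\pi ny/t$ stays in a compact subset of $(0,1)$. Semiclassical operators with compactly supported symbols are uniformly bounded on $L^p$, and $\phi$ is negligible away from the unit cosphere bundle. By a microlocal partition of unity, it suffices to prove the theorem for the norm of $u$ on $[0,1]\times Y'$, where $Y'$ is a compact interval in the interior of $Y$.

The function $u$ is an eigenfunction with the same eigenvalue as $\phi$. By \eqref{Debye} and \eqref{RS}, we have $u=u^++u^-+O(1)$, where
\[
 u^\pm=t^{-1/2}\sum_n\tilde\lambda(n)c_\pm(y,n/t)e^{\pm it\Psi(2\pi ny/t)}e(nx)
\]
and the $c_\pm$ are smooth with bounded derivatives.

\subsection{Balls of large mass}
Let $1/T\le r\le r_0$, where $r_0$ is small and fixed. Let $\mathcal B_r$ be the set of $z$ in a fixed small neighbourhood of $[0,1]\times Y'$ for which the mean of $|u|^2$ over $B(z,r)$ exceeds a large constant $C$.

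\begin{lemma}\label{lem:balls}
For every $\varepsilon>0$ we have $\sum_{T\le t_j\le2T}L_j|\mathcal B_r|\ll T^2(rT)^{-1+\varepsilon}$.
\end{lemma}

\begin{proof}
Majorize the average in $x$ by a nonnegative kernel with frequencies $|h|\le1/r$. By \eqref{RS}, the zeroth Fourier coefficient of $|u^\pm|^2$ is $O(1)$. Chebyshev's inequality and Parseval's formula give
\[
 |\mathcal B_r|\ll T^{-2}\sum_\pm\sum_{1\le h\le1/r}\int\Big|\sum_n\tilde\lambda(n)\tilde\lambda(n+h)c^\pm_h(y,n/t)e^{\pm i\varphi_h(n,y)}\Big|^2\dd y .
\]
Here the $c_h^\pm$ are smooth and compactly supported, uniformly in $h$, and
\[
 \varphi_h(n,y)=t\Psi(2\pi(n+h)y/t)-t\Psi(2\pi ny/t).
\]
On the support we have $\partial_n^a\partial_y^b\varphi_h\ll hT^{-a}$ and $|\partial_n\partial_y\varphi_h|\asymp h/T$.

Split the range $n\ll T$ into intervals $I$ of length $B=\lceil T/h\rceil$, independently of $j$. In each interval which meets the support choose a point $m$ of the support. On $I$ we can write
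\[
 c_h^\pm e^{\pm i\varphi_h(n,y)}=e^{\pm i\varphi_h(m,y)}\sum_{k\in\mathbb Z}g_{I,k}(y)\,e\Big(\frac{kn}{4B}\Big),
\]
where $g_{I,k}$ and its derivatives decay rapidly in $k$. The $y$-derivatives of the phases at $m$ and $m'$ differ by $\asymp|m-m'|/B$. So integration by parts shows that different intervals are almost orthogonal, and the integral is
\[
 \ll L_j^{-2}\sum_k(1+|k|)^{-2}\sum_I\Big|\sum_{n\in I}\lambda_j(n)\lambda_j(n+h)\,e\Big(\frac{kn}{4B}\Big)\Big|^2 .
\]

The coefficients no longer depend on $j$. We use the Hecke relation
\[
 \lambda_j(n)\lambda_j(n+h)=\sum_{d\mid(n,h)}\lambda_j\big(n(n+h)/d^2\big).
\]
For fixed $d\mid h$, apply Lemma \ref{lem:Kuz} to each $I$ and sum over $I$. The result is
\[
 \ll(T^2+T^{1+\varepsilon}B)\,T/d\ll T^3B^\varepsilon/d,
\]
since $B\ll T$. By Minkowski's inequality in $d$, we conclude that
\[
 \sum_jL_j|\mathcal B_r|\ll T\sum_{h\le1/r}(T/h)^\varepsilon\Big(\sum_{d\mid h}d^{-1/2}\Big)^2\ll T^2(rT)^{-1+\varepsilon}.\qedhere
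\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:Lp}}
Let $r(z)$ be the largest dyadic $r\in[1/T,r_0]$ such that the mean of $|u|^2$ over $B(z,r)$ exceeds $4C$. If there is none, then $u(z)\ll1$ by elliptic regularity. By \eqref{RS} we have $r(z)\le r_0/4$ when $C$ is large.

Suppose that $r(z)=r$. Then $B(z,r)\subset\mathcal B_{2r}$, and the mean of $|u|^2$ over $B(z,2r)$ is at most $4C$. Rescale this ball to unit size and apply Sogge's local $L^6$ estimate \cite{Sog,KTZ}. It shows that the mean of $|u|^6$ over $B(z,r)$ is $O(rT)$. By H\"older's inequality, the mean of $|u|^p$ is $O((rT)^{(p-2)/4})$. Covering the set $\{r(z)=r\}$ by such balls with bounded overlap, we get
\[
 \|u\|_p^p\ll1+D_j,\qquad D_j=\sum_{r\text{ dyadic}}(rT)^{(p-2)/4}|\mathcal B_{2r}|.
\]
Since $p<6$, Lemma \ref{lem:balls} gives $\sum_jL_jD_j\ll T^2$. Lemma \ref{lem:Kuz} gives $\sum_jL_j^{-1}\ll T^2$. Hence $\sum_jD_j^{1/2}\ll T^2$, and the theorem follows from Markov's inequality. \qed

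\section{Value distribution of Hecke--Maass cusp forms}\label{sec:value}

A \emph{Berry field} of radius $r$ is the centred Gaussian field on $\R^2$ with covariance $J_0(r|x|)$. Finite families of independent Berry fields are ergodic, since their covariances tend to zero. In this section $z=x+iy$ is distributed according to $\nu$ on the fundamental domain. We pass to subsequences freely, because all limits turn out to be the same.

\subsection{One form}
\begin{lemma}\label{lem:one}
The field $w\mapsto\phi_j(z+yw/t_j)$ converges in law, jointly with $z$, to a Berry field of radius one which is independent of $z$. The functions $\phi_j^4$ are uniformly integrable.
\end{lemma}

\begin{proof}
By \eqref{Zhu} and elliptic regularity, these fields and their derivatives are locally bounded in $L^4$. So we have a limit $\dd\nu(z)\,P_z$. A translation of $w$ amounts to moving $z$ by $O(1/t)$ and rescaling $w$ by $1+O(1/t)$. Hence almost every $P_z$ is the law of a stationary solution $X$ of $\nabla^2X+X=0$. Let $\sigma_X$ be the spectral measure of the ergodic component of $X$. QUE says that $\E_z\sigma_X=\sigma$.

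For a trigonometric polynomial $a$ define $\mathcal D_a$ by linearity and
\[
 \mathcal D_{e^{\pm ik\theta}}=\big(y(\partial_x\pm i\partial_y)/it\big)^k\qquad(k\ge0).
\]
Then $u=\mathcal D_a\phi$ satisfies
\begin{equation}\label{quasi}
 y^2\nabla^2u+t^2u=O(t)\quad\text{in }L^4_{\rm loc}.
\end{equation}
So the current $t^{-1}\operatorname{Im}(\bar u\nabla u)$ and its divergence are bounded in $L^2_{\rm loc}$. The same is true of its local average, which converges in law to $y^{-1}\int|a|^2\xi\,\dd\sigma_X$.

Take two such averaged currents, for $a$ and $b$. Up to strongly convergent terms they are rotated gradients. By \cite[Lemma 1.2]{FMP} we may assume, without changing the limit law, that their squares are uniformly integrable. The weak continuity of Jacobians then gives
\[
 \E_z\iint|a(\xi)b(\xi')|^2\,\xi\wedge\xi'\,\dd\sigma_X\dd\sigma_X=\iint|a(\xi)b(\xi')|^2\,\xi\wedge\xi'\,\dd\sigma\,\dd\sigma .
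\]
Thus $\E_z[\sigma_X\otimes\sigma_X]=\sigma\otimes\sigma$ away from $\xi=\pm\xi'$. As $\sigma_X$ is symmetric, Lemma \ref{lem:Wick} gives
\[
 \E_zX(0)^4=3+3\,\E_z\sum_\xi\sigma_X(\{\xi\})^2 .
\]
By \eqref{Zhu} and Fatou's lemma, $\sigma_X$ almost surely has no atoms. So $\E_z[\sigma_X\otimes\sigma_X]=\sigma\otimes\sigma$ everywhere, and therefore $\sigma_X=\sigma$ almost surely. By Theorem \ref{thm:rigid}, almost every ergodic component is the Berry field. Its fourth moment is the limit in \eqref{Zhu}, which gives the uniform integrability.
\end{proof}

\subsection{Couplings of Berry fields}
\begin{lemma}\label{lem:couple}
Let $X=(X_1,\dots,X_k)$ be stationary and ergodic, and suppose that each $X_l$ is a Berry field of some radius $r_l>0$. Then $X$ is jointly Gaussian.
\end{lemma}

\begin{proof}
Let $\ell(X)$ be a finite real linear combination of values of the $X_l$. Let $\Pi_0$ be the spectral projection onto the union of the circles of radii $r_l$. Put
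\[
 \chi=\E e^{i\ell(X)},\qquad W=\Pi_0e^{i\ell(X)}-i\chi\,\ell(X).
\]
It suffices to show that $W$ is orthogonal to every $X_l(h)$. Indeed, this gives $\E[\ell e^{i\ell}]=i\,\E[e^{i\ell}]\,\E[\ell^2]$ for every $\ell$. Applied to the multiples of $\ell$, this is the differential equation of the Gaussian characteristic function.

We first show that $W$ can be recovered through any amount of noise. Let $Z$ be a tuple of independent Berry fields with the same radii, independent of $X$, and let $M>0$. Expand $e^{iM\ell(Z)}=c\,(1+iM\ell(Z)+\cdots)$ in Wiener chaos, where $c\ne0$. The omitted terms have absolutely continuous spectrum in the plane, and so do their products with $e^{i\ell(X)}$. The spectral measure of $e^{i\ell(X)}-\chi$ has no atom at the origin, and circles with different centres meet in at most two points. So $\Pi_0$ also kills $(e^{i\ell(X)}-\chi)\ell(Z)$. Therefore
\[
 \Pi_0e^{i\ell(X+MZ)}=c\,\big(W+i\chi\,\ell(X+MZ)\big),
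\]
and $W$ is a function of the field $X+MZ$.

Now let $w$ be any real bounded Lipschitz function of finitely many values of $X+MZ$. We claim that
\begin{equation}\label{info}
 |\E[wX_l(h)]|\ll\|w\|_2/M,
\end{equation}
with a constant depending only on the radii. Approximating $W$ by such functions and letting $M\to\infty$ will finish the proof.

By translation we may take $h=0$. Expand each $X_l$ in the functions $J_n(r_l|x|)e^{in\arg x}$. Let $\mathbf x_l$ be the vector of its normalized real coefficients with $|n|\le2r_lR$. It is a standard Gaussian vector of dimension $O(R)$. Let $\mathbf x=(\mathbf x_l)_l$, define $\mathbf z$ in the same way, and put $\mathbf o=\mathbf x+M\mathbf z$. The omitted terms are negligible on $B_{3R/2}$, and $\int_0^RJ_n(u)^2u\,\dd u\ll R$ uniformly in $n$. So
\[
 \E[wX_l(0)]=\E\avg_{x\in B_R}w(x)X_l(x)=\E[\mathbf x_l\cdot\mathbf g(\mathbf o)]+o(1)
\]
as $R\to\infty$, for a function $\mathbf g$ with $\E|\mathbf g|^2\ll(\|w\|_2^2+o(1))/R$.

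The entropy of a probability measure relative to the standard Gaussian is at least half the squared length of its mean. With $I$ denoting mutual information, it follows that
\[
 \E\big|\E[\mathbf x_l\mid\mathbf o]\big|^2\le2I(\mathbf x_l;\mathbf o)\le2I(\mathbf x;\mathbf o)\le\E|\mathbf x|^2/M^2\ll R/M^2 .
\]
The Cauchy--Schwarz inequality now gives \eqref{info}.
\end{proof}

\subsection{Two forms with close spectral parameters}
\begin{lemma}\label{lem:two}
Let $\phi\ne\phi'$ have spectral parameters $t,t'\to\infty$ with $t'/t\to1$. In any joint limit of their fields at the scale $1/t$, the two fields are uncorrelated on almost every ergodic component.
\end{lemma}

\begin{proof}
Put $F(a)(z,s)=e^{i(t-t')s}\langle\phi'\,\mathcal D_a\phi\rangle(z)$ for $0<s<1$, where the brackets denote the local average. By Lemma \ref{lem:one} both marginals of almost every component are Berry fields, so the cross-spectral density is bounded by one. Together with uniform integrability, this gives the bound required in Lemma \ref{lem:avg}, for the trigonometric polynomials in $L^2(\sigma)$.

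With $u=\mathcal D_a\phi$, formula \eqref{quasi} gives
\[
 \dv\big(2\phi'\nabla u-\nabla(u\phi')\big)=y^{-2}(t'^2-t^2)u\phi'+O(t)\quad\text{in }L^2_{\rm loc}.
\]
Divide by $2it$ and take local averages. We find that
\[
 \partial_x\big(y^{-1}F(\xi_1a)\big)+\partial_y\big(y^{-1}F(\xi_2a)\big)-\partial_s\big(y^{-2}F(a)\big)
\]
is precompact in $H^{-1}_{\rm loc}$. For $k\ne0$ the function $y(k_1\xi_1+k_2\xi_2)-k_3$ has at most two zeros on the circle. So Lemma \ref{lem:avg} shows that $F(a)$ is precompact in $L^2_{\rm loc}$. It remains to show that its weak limit is zero.

This is clear if $|t-t'|\to\infty$. If $t-t'$ converges, we argue as in Zelditch \cite{Zel}. The off-diagonal microlocal measure of $\phi$ and $\phi'$ has a bounded density on $S^*\X$, by QUE and the Cauchy--Schwarz inequality. By Egorov's theorem this density is an eigenfunction of the geodesic flow. The flow is mixing, so the density is constant. No mass escapes, so the constant is $\lim\langle\phi,\phi'\rangle=0$.
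\end{proof}

\subsection{Proof of Theorems \ref{thm:fifth} and \ref{thm:joint}}
We show by induction on $k$ that $(\phi_{j_1}(z),\dots,\phi_{j_k}(z))$ converges in law, jointly with $z$, to a standard Gaussian vector independent of $z$. Let $t$ be the largest spectral parameter, and assume that $t_{j_l}/t\to r_l\in[0,1]$. Take a joint limit of the fields $\phi_{j_l}(z+yw/t)$, and condition on $z$.

The fields with $r_l>0$ are Berry fields by Lemma \ref{lem:one}. They remain so on almost every ergodic component, and there they are jointly Gaussian by Lemma \ref{lem:couple}. Two of them are uncorrelated if their radii differ, since their spectra are then disjoint. If their radii agree, they are uncorrelated by Lemma \ref{lem:two}. So these fields are independent, and their joint law is ergodic.

The fields with $r_l=0$ are constant in $w$. They are therefore independent of this ergodic family. By the inductive hypothesis they are independent standard Gaussians. This completes the induction. Together with the uniform integrability in Lemma \ref{lem:one}, it proves Theorem \ref{thm:joint}.

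Now fix $\psi\in C_c(\X)$ and $2\le p<q<6$. Along any sequence of forms which is bounded in $L^q(\operatorname{supp}\psi)$, Theorem \ref{thm:joint} gives
\begin{equation}\label{absmom}
 \int_\X\psi\,|\phi_j|^p\,\dd\nu\to\E|N|^p\int_\X\psi\,\dd\nu .
\end{equation}
By Theorem \ref{thm:Lp} and Weyl's law, \eqref{absmom} therefore holds in density. A diagonal argument gives one set $\mathcal J$ of density one along which it holds for a sequence of exponents $p\uparrow6$ and a sequence of nonnegative cutoffs $\psi$ exhausting $\X$.

Hence the forms $\phi_j$ with $j\in\mathcal J$ are bounded in $L^p(K)$ for every compact $K$ and every $p<6$. All the integrands in Theorem \ref{thm:fifth} are thus uniformly integrable, and their limits are given by Theorem \ref{thm:joint}. \qed

\end{document}
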